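\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\Op}{\mathbf O}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\PP}{\mathbf P}
\newcommand{\Mfd}{\mathbf{Mfd}}
\newcommand{\C}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\R}{\mathcal R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The $A_\infty$ operad and surfaces without boundary}
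\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Costello showed that the moduli spaces of surfaces with boundary are freely generated by the cyclic $A_\infty$ operad, so that a cyclic $A_\infty$ algebra defines a field theory on such surfaces. Here the restriction on the boundary is removed. The theory extends to all surfaces, with Hochschild homology as its closed sector, exactly when the Mukai pairing is perfect. The extension is then unique up to contractible choice, and in a stable category every other extension is uniquely the sum of this one and a purely closed theory. The main step holds in every dimension $n\ge 2$: the bordism category is obtained from its positive boundary subcategory by freely making one pairing perfect.
\end{abstract}
\maketitle

\section{Introduction}

Costello \cite{cos04} proved that the modular operad of Riemann surfaces with boundary is, up to homotopy, the modular envelope of the cyclic $A_\infty$ operad. In terms of algebras, this says that a cyclic $A_\infty$ algebra $A$ carries an action of these moduli spaces, and that the action involves no further choice. Braun \cite{bra} and Giansiracusa \cite{gia} gave versions for unoriented surfaces and for other tangential structures. In all of them, every component of a surface must have some free boundary.

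If closed strings are assigned the Hochschild homology $HH(A)$, the action extends to the surfaces in which every component has either free or incoming boundary. This is due to Costello \cite{cos07} over $\mathbb Q$, to Wahl and Westerland \cite{ww} over $\mathbb Z$, and to Barkan, Steinebrunner and Zhang \cite{bsz} at the level of spaces. The remaining \emph{positive boundary condition} excludes closed surfaces, so the moduli space $\mathcal M_g$ does not act. It also excludes the disc and the cylinder with only outgoing boundary, so the closed sector has no unit and no self-gluing.

In this note I determine exactly when this last condition can be removed, and in how many ways.

Let $\B$ be the symmetric monoidal $\infty$-category whose objects are disjoint unions of intervals and circles, and whose morphism spaces are the moduli spaces of all compact oriented surfaces with incoming, outgoing and free boundary. It has subcategories
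\[
\Op\subset \B^+\subset \B\supset \B^{cl}.
\]
Here $\B^+$ is defined by the positive boundary condition, $\Op$ is the full subcategory of $\B^+$ on unions of intervals, and $\B^{cl}$ consists of circles and surfaces with no free boundary. Symmetric monoidal functors on $\Op$, $\B^{cl}$ and $\B$ will be called \emph{open}, \emph{closed} and \emph{full} theories.

Open theories are what Costello's theorem describes: they are unital cyclic $A_\infty$ algebras, the algebra $A$ being the value on the interval. (For chain complexes over $\mathbb Q$ see \cite{cos04,cos07}; for a general target this has been announced by Barkan and Steinebrunner, see \cite{bsz,ste}. My proofs start from the open theory.) The cylinder with two incoming ends lies in $\B^+$, and gives the \emph{Mukai pairing} $HH(A)\otimes HH(A)\to\one$. I call an open theory \emph{nondegenerate} if this pairing is perfect. I call a full theory $Z$ \emph{minimal} if the canonical map $HH(A)\to Z(S^1)$ is an equivalence.

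\begin{theorem}\label{main}
Let $\C$ be a symmetric monoidal $\infty$-category with geometric realizations, preserved by the tensor product in each variable. Consider theories with values in $\C$.
\begin{enumerate}
\item Restriction to $\Op$ is a homotopy equivalence
\[
\{\text{minimal full theories}\}\ \simeq\ \{\text{nondegenerate open theories}\}.
\]
\item Suppose that $\C$ is stable and presentable, and that its tensor product preserves colimits in each variable. Then adding a closed theory to the minimal extension gives a homotopy equivalence
\begin{multline*}
\{\text{nondegenerate open theories}\}\times\{\text{closed theories}\}\\
\simeq\ \{\text{full theories with nondegenerate open part}\}
\end{multline*}
over the space of open theories.
\end{enumerate}
\end{theorem}

Thus the passage from surfaces with boundary to all surfaces costs one condition and no data. In the second part nothing is assumed about the closed sector. Once the Mukai pairing is perfect, a full theory consists of a cyclic $A_\infty$ algebra and a closed theory, with no relation between the two. An example at the end of the note shows that this fails for degenerate algebras.

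\begin{corollary}\label{smooth}
Consider an open theory in chain complexes over a field, whose algebra is homologically smooth. It has a minimal extension to all surfaces, unique up to contractible choice. Every extension to all surfaces is the sum of this one and a closed theory.
\end{corollary}

The theorem is deduced from \cite{bsz} and from a statement about manifolds of any dimension. Let $\B^+\subset\B$ now be formed from $n$-manifolds, with the free boundary labelled by an arbitrary set of D-branes. Let $S=S^{n-1}$, and let $\beta:S\sqcup\overline S\to\emptyset$ be the cylinder.

\begin{theorem}\label{envelope}
Let $n\ge2$ and let $\C$ be any symmetric monoidal $\infty$-category. A symmetric monoidal functor $Z:\B^+\to\C$ extends to $\B$ if and only if the pairing $Z(\beta)$ is perfect. In that case the space of extensions is contractible.
\end{theorem}

A perfect pairing is what allows inputs to be traded for outputs, so this can be viewed as an envelope theorem of the same kind as Costello's. When there is no free boundary and $\C$ is a Picard groupoid, it is the positive boundary theorem of Galatius, Madsen, Tillmann and Weiss \cite[\S6]{gmtw}.

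The existence of an extension for smooth algebras has long been expected; see Kontsevich and Soibelman \cite{ks}. It would follow from the cobordism hypothesis with boundary conditions, a proof of which was outlined by Lurie \cite{lur}. I do not use the cobordism hypothesis, and it does not address Theorem \ref{main}(2) or Theorem \ref{envelope}, where the theories are not assumed to extend to points. For certain monoidal categories in place of $A$, extensions to all surfaces have been constructed directly, see \cite{mw} and \cite[\S7]{cp}. The latter also voices the expectation that a nondegenerate pairing should suffice. For semisimple algebras in vector spaces, the splitting in Theorem \ref{main}(2) goes back to Moore and Segal \cite{ms}. At the level of homology it is familiar from generation criteria for Fukaya categories \cite{gan}.

The proof borrows two tools. One is the contractibility of the Ran space, due to Beilinson and Drinfeld \cite{bd}. The other is Lurie's theorem that the existence of a unit is a property of an $E_n$ algebra. Weak units are used in a related way in Harpaz's proof of the one-dimensional cobordism hypothesis \cite{har}.

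\section{Categories of manifolds}

From now on a \emph{tensor category} is a symmetric monoidal $\infty$-category, and colimits and fibres are meant in the homotopy sense. I write $\Th(\X,\C)$ for the space of tensor functors $\X\to\C$, and $\widehat\X$ for the idempotent completion of $\X$. A pairing is \emph{perfect} if it is the evaluation map of a duality.

\subsection{Recollections on bordism categories}

Fix $n\geq 2$ and a set $\Lambda$ of labels. An object of $\B$ is a compact oriented $(n-1)$-manifold whose boundary components are labelled by $\Lambda$. A morphism $W:M\to N$ is a compact oriented $n$-manifold with corners. Its boundary consists of the incoming part $M$, the outgoing part $N$, and a compatibly labelled free part. The space $\B(M,N)$ is the disjoint union, over diffeomorphism types, of the spaces $B\mathrm{Diff}(W\ \mathrm{rel}\ M\sqcup N)$.

For one label this is the category $\mathrm{Bord}^\partial_n$ of \cite{bsz}, and for $\Lambda=\emptyset$ it is the usual bordism category. Every object $M$ has a dual $\overline M$, with the cylinder as evaluation.

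I need two tensor subcategories $\A\subset\B^+\subset\B$, containing all objects. A bordism lies in $\A$ if each of its components meets the incoming boundary. It lies in $\B^+$ if each component meets the incoming or the free boundary.

Let $\Mfd$ be the tensor category whose objects are the bordisms $V:\emptyset\to\partial V$. Here $\partial V$ denotes the outgoing boundary only. The morphism space $\Emb(V,W)$ consists of the embeddings $V\to W\setminus\partial W$ which preserve orientations and labels, and under which the free boundary of $W$ pulls back to that of $V$.

\begin{theorem}[{\cite[\S2]{bsz}}]\label{slice}
There is an equivalence of tensor categories $\Mfd\simeq\B_{\emptyset/}$, which sends an embedding $V\to W$ to the complementary bordism $\partial V\to\partial W$.
\end{theorem}

This is stated in \cite{bsz} for one label. With more labels, one passes on both sides to those components of the morphism spaces which respect the labels.

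We obtain a tensor functor $\partial:\Mfd\to\B$, which is a left fibration. We also obtain a \emph{tautological} monoidal transformation $\one\to\partial$, whose component at $V$ is $V$ itself.

\subsection{Freely adjoining vectors}

The following construction is the $\infty$-categorical form of one of Hermida and Tennent \cite{ht}.

\begin{lemma}\label{adjoin}
Let $\partial:\V\to\X$ be a tensor functor between small tensor categories. There is an essentially surjective tensor functor $\X\to\X[\V]$, and a monoidal transformation $\tau_V:\one\to\partial V$ in $\X[\V]$, with the following properties.
\begin{enumerate}
\item The space of extensions of a tensor functor $Z:\X\to\C$ to $\X[\V]$ is equivalent, by way of $\tau$, to the space of monoidal transformations $\one\to Z\partial$ of functors on $\V$.
\item The maps $f\mapsto f\circ(\tau_V\otimes\id_M)$ induce an equivalence
\[
\colim_{V\in\V^{op}}\X(\partial V\otimes M,N)\simeq\X[\V](M,N).
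\]
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\mathcal D=\Fun(\X,\mathrm{Spaces})$ the Day convolution and put $h_M=\X(M,-)$, so that $h_M\otimes h_N=h_{M\otimes N}$. Let
\[
T=\colim_{V\in\V^{op}}h_{\partial V}.
\]
As the colimit of a tensor functor, $T$ is a commutative algebra, and algebra maps out of $T$ are the same as monoidal cocones. (This is operadic left Kan extension along $\V^{op}\to\ast$, see \cite[\S3.1.3]{ha}.) Define $\X[\V]^{op}$ to be the category of free $T$-modules of the form $T\otimes h_M$.

The space of maps from $T\otimes h_N$ to a module $G$ is $G(N)$. Taking $G=T\otimes h_M$ gives (2).

The functors $G\mapsto G(N)$ preserve colimits and jointly detect equivalences. Hence the category of all $T$-modules is $\Fun(\X[\V],\mathrm{Spaces})$. We may take $\C$ to be small. An extension of $Z$ is then the same as an extension of $Z_!:\mathcal D\to\Fun(\C,\mathrm{Spaces})$ to a colimit preserving tensor functor on $T$-modules. By \cite[\S4.8.5]{ha}, these are classified by algebra maps $Z_!T\to\one$. Such a map is a monoidal cocone $h_{Z\partial V}\to h_\one$, which proves (1).
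\end{proof}

By (1), $\X'[\V]$ is the pushout $\X'\sqcup_\X\X[\V]$ for any tensor functor $\X\to\X'$. A product of tensor categories is also their coproduct, so $\X[\V\times\V']=\X[\V]\sqcup_\X\X[\V']$.

\subsection{Coloured bordisms}

Suppose that $V$ is non-empty and embedded in a connected $W$. Then every component of the complement meets $\partial V$, for otherwise it would be open and closed in $W$. So $\partial$ takes embeddings which are surjective on $\pi_0$ to morphisms of $\A$.

Define two tensor subcategories of $\Mfd$. In both, the morphisms are the embeddings which are surjective on $\pi_0$.
\begin{itemize}
\item The objects of $\R$ are the finite disjoint unions of discs $D^n$, without free boundary.
\item The objects of $\Q$ are the manifolds in which every component has free boundary.
\end{itemize}
Both contain the empty manifold, as an isolated object.

\begin{lemma}\label{ran}
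If $W$ is connected, the colimit of $\Emb(U,W)$ over non-empty $U\in\R^{op}$ is contractible.
\end{lemma}

\begin{proof}
For an open subset $O$ of the interior $W^\circ$, put $E(O)=\colim_{U\neq\emptyset}\Emb(U,O)$. Let $\Ran(O)$ be the space of non-empty finite subsets of $O$. The Ran space of a connected manifold is weakly contractible \cite{bd}, \cite[Theorem 5.5.1.6]{ha}.

Let $\mathcal P$ be the poset of open subsets of $W^\circ$ which are finite disjoint unions of open discs. Those containing a given finite set form a cofiltered poset. A space is the homotopy colimit of a poset of open subsets whenever those containing any given point form a contractible poset \cite[Theorem A.3.1]{ha}. Apply this to $\Ran(W^\circ)$, and to the framed configuration spaces, which are naturally equivalent to the spaces $\Emb(U,-)$. We find
\[
E(W^\circ)\simeq\colim_{O\in\mathcal P}E(O),\qquad \Ran(W^\circ)\simeq\colim_{O\in\mathcal P}\Ran(O).
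\]
For $O\in\mathcal P$, both $\Ran(O)$ and $E(O)$ map naturally to the set of non-empty subsets of $\pi_0O$. The fibres of the first map are products of Ran spaces of discs. The fibre of the second over $J$ is the classifying space of the category of embeddings $U\to O$ meeting exactly the components in $J$, and this category has a terminal object. So both maps are equivalences, and $E(W^\circ)\simeq\Ran(W^\circ)\simeq\ast$.
\end{proof}

Now let $\X$ be one of $\A,\B^+,\B$, let $\V$ be one of $\R,\Q,\R\times\Q$, and put $\Y=\X[\V]$. The tautological transformation defines a tensor functor $q:\Y\to\B$.

\begin{definition}
A \emph{colouring} of a bordism $W$ consists of
\begin{itemize}
\item a set of components, called \emph{red}, if $\R$ is a factor of $\V$;
\item a set of components with free boundary, called \emph{blue}, if $\Q$ is a factor of $\V$.
\end{itemize}
A component may have both colours. Every component with no colour is required to lie in $\X$.
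\end{definition}

\begin{proposition}\label{colour}
The fibre of $q:\Y(M,N)\to\B(M,N)$ over $W$ is equivalent to the set of colourings of $W$. A component of a composite, or of a tensor product, has a given colour if and only if one of its pieces does.
\end{proposition}

\begin{proof}
By duality, regard $W$ as a bordism $\emptyset\to\overline M\sqcup N$. By Theorem \ref{slice}, the fibre of $\B(\partial V\sqcup M,N)\to\B(M,N)$ over $W$ is $\Emb(V,W)$, naturally in $V$. The complement of an embedding lies in $\X$ precisely when all the components of $W$ which it misses lie in $\X$. Colimits of spaces commute with taking fibres. So by Lemma \ref{adjoin}, the fibre of $q$ is the classifying space of the category of objects of $\V$ equipped with such an embedding in $W$.

Call a component of $W$ red if it meets the part of $V$ coming from $\R$, and blue if it meets the part coming from $\Q$. Morphisms of $\V$ preserve this colouring, because they are surjective on $\pi_0$. The subcategory belonging to one colouring is a product over the components of $W$. It remains to show that it is contractible when $W$ is connected. There are four cases.

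With no colour, the category is a point. For red alone, use Lemma \ref{ran}. For blue alone, $W$ itself is a terminal object.

For both colours, we must compute $\colim_U\colim_V\Emb(U\sqcup V,W)$, over non-empty $U\in\R^{op}$ and $V\in\Q^{op}$. The inner colimit maps to $\Emb(U,W)$. By isotopy extension, its fibre is $\colim_V\Emb(V,W')$, where $W'$ is the complement of the open discs. Since $n\ge2$, the manifold $W'$ is connected, and it has free boundary. The fibre is therefore contractible by the blue case, and we are reduced to the red case.

Finally, $\tau$ is monoidal. So composites and tensor products of morphisms represented by $V_1\subset W_1$ and $V_2\subset W_2$ are represented by $V_1\sqcup V_2$. This gives the last statement.
\end{proof}

Call a colouring \emph{saturated} if every component has all the colours available to it. Saturated colourings are closed under composition and tensor product.

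Let $e_M\in\Y(M,M)$ be the identity bordism with its saturated colouring. It is an idempotent of the fibre of $q$ over $\id_M$. This fibre is a discrete monoid, so $e_M$ is a coherent idempotent. It therefore has an image $\widetilde M$ in $\widehat\Y$, with $q(\widetilde M)=M$ and $\widetilde M\otimes\widetilde N\simeq\widetilde{M\sqcup N}$. The maps $\widetilde M\to\widetilde N$ are the bordisms whose colouring is saturated on each component meeting $M\sqcup N$.

Let $\Y^\circ\subset\widehat\Y$ be the tensor subcategory consisting of the objects $\widetilde M$ and the morphisms which are saturated on all components.

\begin{corollary}\label{saturated}
If $\R$ is a factor of $\V$, or if $\X=\B$, then $q$ restricts to an equivalence $\Y^\circ\simeq\B$. For $\Y=\A[\Q]$ it restricts to an equivalence $\Y^\circ\simeq\B^+$.
\end{corollary}

\begin{proof}
A bordism has at most one saturated colouring. In the first cases it always has one. In the last case it has one exactly when its components without free boundary lie in $\A$.
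\end{proof}

When $\V=\R$, I write $s:\B\to\widehat\Y$ for the inverse equivalence followed by the inclusion. This functor paints everything red. It is compatible with the functors $\A[\R]\to\B^+[\R]\to\B[\R]$.

\section{The bordism category as an envelope}

This section proves Theorem \ref{envelope}. The idea is to evaluate a manifold without incoming boundary by cutting out some discs, and inserting the unit of the algebra $Z(S)$ at the resulting spheres. By Lemma \ref{ran}, the choice of discs is contractible. I first carry this out for $\A$, and then compare $\A$ with $\B^+$.

\subsection{Bordisms with incoming boundary}

\begin{proposition}\label{incoming}
Restriction identifies $\Th(\B,\C)$ with the union of those components of $\Th(\A,\C)$ on which $Z(\beta)$ is perfect.
\end{proposition}

A \emph{quasi-unit} of a non-unital $E_n$ algebra $C$ is a map $\xi:\one\to C$ such that multiplication by $\xi$ is homotopic to the identity. Any two quasi-units are homotopic, as each is homotopic to their product. Lurie \cite[Theorem 5.4.4.5]{ha} shows that forgetting the unit is an equivalence from $E_n$ algebras to the non-unital $E_n$ algebras which admit a quasi-unit, with the maps which preserve quasi-units.

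Since $\one$ is the initial $E_n$ algebra, we deduce the following. If $C$ has a quasi-unit, then the space of non-unital algebra maps $\one\to C$ which are quasi-units is contractible. The same holds for framed $E_n$ algebras, since maps of these are the $SO(n)$ homotopy fixed points of maps of $E_n$ algebras.

\begin{proof}[Proof of Proposition \ref{incoming}]
The pairing $\beta$ is perfect in $\B$, so the condition is necessary. Suppose that $Z(\beta)$ is perfect. We must show that the space of extensions of $Z$ is contractible. As $\A$ contains all objects of $\B$, we may assume that $\C$ is idempotent complete.

Let $\Y=\A[\R]$. In a morphism $f:M\to N$ of $\Y$, each uncoloured component meets $M$. So $f\circ e_M$ is entirely red, and by Proposition \ref{colour} the map
\[
q:\widehat\Y(\widetilde M,N)\to\B(M,N)
\]
is an equivalence. Passing to retracts, we see that $s$ is a fully faithful left adjoint of $q:\widehat\Y\to\widehat\B$. The counit is the inclusion $\widetilde M\to M$.

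It follows that $q$ is the localization at these inclusions. The maps inverted by $q$ are closed under tensor products, so it is also a localization of tensor categories \cite[Proposition 4.1.7.4]{ha}. Hence the extensions of $Z$ to $\B$ are exactly those extensions to $\Y$ which send each $e_M$ to a map homotopic to the identity.

The category $\R$ is the symmetric monoidal envelope of the non-unital framed little $n$-discs operad. By Lemma \ref{adjoin}, an extension of $Z$ to $\Y$ is therefore a map $\xi:\one\to Z(S)$ of non-unital framed $E_n$ algebras. For connected $M$ it sends $e_M$ to
\[
Z(P_M)\circ(\xi\otimes\id),
\]
where $P_M:S\sqcup M\to M$ is the cylinder on $M$ with an open disc removed. For $M=S$ this is multiplication by $\xi$. So if the extension descends to $\B$, then $\xi$ is a quasi-unit.

Let $\overline D:\overline S\to\emptyset$ be the disc with incoming boundary. Since $Z(\beta)$ is perfect, there is a map $\xi_0:\one\to Z(S)$ with $Z(\beta)\circ(\xi_0\otimes\id)\simeq Z(\overline D)$. Let $P'_M:M\to\overline S\sqcup M$ be the manifold $P_M$ with the sphere made outgoing. It lies in $\A$, and $P_M=(\beta\sqcup\id_M)\circ(\id_S\sqcup P'_M)$. Therefore
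\[
Z(P_M)\circ(\xi_0\otimes\id)\simeq Z\big((\overline D\sqcup\id_M)\circ P'_M\big)\simeq\id_{Z(M)}.
\]
In particular $\xi_0$ is a quasi-unit. Any other quasi-unit is homotopic to $\xi_0$, so it too acts as the identity on every $Z(M)$.

The extensions of $Z$ to $\B$ are thus exactly the algebra maps $\xi$ which are quasi-units. We have seen that these form a contractible space.
\end{proof}

\subsection{Bordisms with free boundary}

Let $i:\B^+\to\B$ be the inclusion. Let $\PP=\B\sqcup_\A\B^+$ be the pushout of tensor categories, with its functors $v:\B\to\PP$ and $u:\B^+\to\PP$. There is a tensor functor $r:\PP\to\B$ with $rv\simeq\id$ and $ru\simeq i$.

By Proposition \ref{incoming}, restriction along $u$ identifies $\Th(\PP,\C)$ with the union of those components of $\Th(\B^+,\C)$ on which $Z(\beta)$ is perfect. So Theorem \ref{envelope} is the assertion that $r$ is an equivalence. This follows from the next proposition.

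\begin{proposition}\label{compare}
The tensor functors $u$ and $vi$ are equivalent.
\end{proposition}

Indeed, $vr$ and $\id_\PP$ then have equivalent restrictions along $u$. As restriction along $u$ is an inclusion of components, $vr\simeq\id_\PP$.

The issue is that a component with free boundary, but no incoming boundary, now has two values. One is given from the start, and the other is obtained by cutting out discs. I compare them by using both colours at once.

\begin{proof}
For $V\in\Q$ the bordism $V:\emptyset\to\partial V$ lies in $\B^+$, so $q:\A[\Q]\to\B$ factors through $\B^+$. We get a diagram of pushout squares
\[
\xymatrix{
\A\ar[r]\ar[d] & \A[\R]\ar[r]^q\ar[d] & \B\ar[d]\\
\A[\Q]\ar[r]\ar[d]_q & \A[\R\times\Q]\ar[r]\ar[d] & \B[\Q]\ar[d]\\
\B^+\ar[r] & \B^+[\R]\ar[r] & \PP
}
\]
in which the right column composes to $v$ and the bottom row to $u$. For each of the five categories of coloured bordisms, the functor to $\PP$ followed by $r$ is $q$.

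The two functors out of $\A[\R\times\Q]$ each forget one colour. The functors $\A[\R]\to\B^+[\R]$ and $\A[\Q]\to\B[\Q]$ leave colourings unchanged. All four therefore preserve saturated colourings. They restrict to a diagram of tensor categories over $\widehat\PP$,
\[
\A[\R]^\circ\longrightarrow\B^+[\R]^\circ\longleftarrow\A[\R\times\Q]^\circ\longrightarrow\B[\Q]^\circ\longleftarrow\A[\Q]^\circ .
\]
By Corollary \ref{saturated}, $q$ identifies this diagram with
\[
\B=\B=\B=\B\xleftarrow{\ i\ }\B^+.
\]
The functor from the first term to $\widehat\PP$ is $v$, because $\A[\R]\to\PP$ is $vq$. The functor from the last term is $u$, because $\A[\Q]\to\PP$ is $uq$. Hence $vi\simeq u$ as functors to $\widehat\PP$, and so as functors to its full subcategory $\PP$.
\end{proof}

\section{Full theories and $A_\infty$ algebras}

In this section $n=2$ and there is one label. The interval $I$ is an algebra in $\Op$. Its cyclic bar construction is augmented to $S^1$, and the face maps and the augmentation lie in $\A$. So for a tensor functor $Z$ with $A=Z(I)$ there is a canonical map
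\[
\phi:HH(A)\to Z(S^1).
\]
Since a realization can be computed from the face maps alone, $\phi$ depends only on $Z|_\A$.

\subsection{Minimal theories}

I use the following results of Barkan, Steinebrunner and Zhang.

\begin{theorem}[\cite{bsz}]\label{bsz}
Let $\C$ be as in Theorem \ref{main}. Restriction of tensor functors from $\B^+$ to $\Op$ has a fully faithful left adjoint $F\mapsto F^+$, given by left Kan extension. Its image consists of the functors for which $\phi$ is an equivalence. Moreover, the restricted Yoneda functor $\B^+\to\Fun(\Op^{op},\mathrm{Spaces})$ is fully faithful.
\end{theorem}

In particular $F^+(S^1)=HH(A)$, and the value of the counit at $S^1$ is $\phi$. The Mukai pairing of $F$ is $F^+(\beta)$.

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Theorem \ref{envelope}, the space of minimal full theories is the space of tensor functors $Z$ on $\B^+$ for which $\phi$ is an equivalence and $Z(\beta)$ is perfect. By Theorem \ref{bsz}, this is the space of open theories $F$ for which $F^+(\beta)$ is perfect.
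\end{proof}

The nondegeneracy condition depends only on the underlying algebra.

\begin{lemma}\label{mukai}
The Mukai pairing is homotopic to the composite
\[
HH(A)\otimes HH(A)\simeq HH(A\otimes A^{op})\to HH(\operatorname{End}A)\xrightarrow{\mathrm{tr}}\one .
\]
\end{lemma}

\begin{proof}
Both pairings are preserved by tensor functors which preserve realizations. So it suffices to treat the universal case, where $\C$ is the closure of $\Op$ under realizations in $\Fun(\Op^{op},\mathrm{Spaces})$. There $F^+$ is the restricted Yoneda functor, which is fully faithful. The displayed composite is therefore given by a surface $\Sigma:S^1\sqcup S^1\to\emptyset$.

Restricting to $A\otimes A$ replaces each incoming circle of $\Sigma$ by a boundary circle carrying one incoming interval. On the other hand, this restriction is $(a,b)\mapsto\mathrm{tr}(x\mapsto axb)$. In $\Op$, that is the annulus with one interval on each boundary circle. Hence $\Sigma$ is the cylinder.
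\end{proof}

Shklyarov \cite{shk} proved that this pairing is perfect for a smooth and proper dg algebra over a field. The algebra of an open theory is dualizable, hence proper. So Corollary \ref{smooth} follows from Theorem \ref{main}.

Part (1) also covers projective theories, such as the theories twisted by $\det^d$ which come from inner products of degree $d$ \cite{cos07}. Let $G$ be the Picard groupoid of $\C$. A projective theory is a theory with values in the quotient $\C_{hG}$, where a morphism $X\to Y$ is an object $L\in G$ with a map $L\otimes X\to Y$. As $\Delta^{op}$ is contractible, simplicial objects of $\C_{hG}$ lift to $\C$, and their realizations can be computed there. So $\C_{hG}$ again satisfies the hypothesis of the theorem.

\subsection{Sums of theories}

From now on $\C$ is as in Theorem \ref{main}(2). For a small tensor category $\X$, let $\St(\X)$ be the opposite of the category of compact objects in $\Fun(\X,\mathrm{Spectra})$. This is the universal idempotent complete stable tensor category under $\X$. Its mapping spectra between objects of $\X$ are $\Sigma^\infty_+\X(M,N)$.

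Let $K=\Sigma^\infty_+\{1,\rho\}$ be the monoid ring of the monoid with $\rho^2=\rho$. Sending $\rho$ to $1$ and to $0$ identifies $K$ with the commutative ring spectrum $\mathbb S\times\mathbb S$.

\begin{lemma}\label{idem}
The space of extensions of a full theory $Z$ to $\B[\R]$ is the discrete set of idempotents $p$ in the commutative ring $\pi_0\C(\one,Z(S^1))$.
\end{lemma}

\begin{proof}
An extension is a map $\one\to Z(S^1)$ of non-unital framed $E_2$ algebras. Forgetting the framing and adjoining a unit, we get the space of maps of $E_2$ ring spectra from $K$ to the mapping spectrum from $\one$ to $Z(S^1)$. Maps of $E_2$ rings out of an \'etale $\mathbb S$-algebra form the discrete set of homomorphisms on $\pi_0$ \cite[\S7.5.4]{ha}. Taking homotopy fixed points for the connected group $SO(2)$ does not change a discrete space.
\end{proof}

I write $(Z,p)$ for this extension, and $pZ$ for its composite with $s:\B\to\widehat{\B[\R]}$. The latter is a full theory. For connected $M$, its value is the summand of $Z(M)$ cut out by $p$.

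\begin{proposition}\label{split}
The map $(Z,p)\mapsto(pZ,(1-p)Z)$ is an equivalence
\[
\Th(\B[\R],\C)\simeq\Th(\B,\C)\times\Th(\B,\C).
\]
\end{proposition}

The \emph{sum} of two full theories is defined by the inverse of this equivalence.

\begin{proof}
The algebra $T$ which defines $\B[\R]$ in Lemma \ref{adjoin} is the left Kan extension along $\partial:\Mfd\to\B$ of the algebra $W\mapsto\colim_{U\in\R^{op}}\Emb(U,W)$. By Lemma \ref{ran}, this is the set valued tensor functor $W\mapsto\{1,\rho\}^{\pi_0W}$. So the commutative algebra $\Sigma^\infty_+T$ is the left Kan extension of $W\mapsto K^{\otimes\pi_0W}$. As $\partial$ is a left fibration,
\[
\Sigma^\infty_+\B[\R](\emptyset,M)=\Sigma^\infty_+T(M)=\colim_{W\in\B(\emptyset,M)}K^{\otimes\pi_0W}.
\]
Now $\St(\B[\R])$ is the opposite of the category of compact $\Sigma^\infty_+T$-modules. Exchanging the two factors of $K$ therefore induces an automorphism $\iota$ of $\St(\B[\R])$ under $\B$. It takes $\rho$ to $1-\rho$, and so takes $(Z,p)$ to $(Z,1-p)$. We must show that
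\[
\Phi:\St(\B\times\B)\to\St(\B[\R]),\qquad\Phi(M_1,M_2)=s(M_1)\otimes\iota s(M_2),
\]
is an equivalence.

For connected $M$ we have $\iota(e_M)=1-e_M$. Hence any $M$ is the direct sum of the objects $\Phi(M_1,M_2)$, over all decompositions $M=M_1\sqcup M_2$. So the image of $\Phi$ generates.

Since all objects have duals, it suffices to check full faithfulness on maps out of the unit. Summing over the decompositions of $M$, the map to be considered is
\[
\Sigma^\infty_+\coprod_{M=M_1\sqcup M_2}\B(\emptyset,M_1)\times\B(\emptyset,M_2)\longrightarrow\colim_{W\in\B(\emptyset,M)}K^{\otimes\pi_0W}.
\]
The space on the left is the covering of $\B(\emptyset,M)$ with fibre $\{1,2\}^{\pi_0W}$. The functor $s$ puts $\rho$ on each component, and $\iota s$ puts $1-\rho$. So the map is the colimit over $W$ of the tensor powers of $(\rho,1-\rho):\mathbb S\oplus\mathbb S\to K$. These are equivalences.
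\end{proof}

\begin{proposition}\label{closed}
Restriction to $\B^{cl}$ is an equivalence from the space of full theories with $Z(I)=0$ to the space of closed theories.
\end{proposition}

\begin{proof}
We must show that $\St(\B^{cl})$ is the idempotent complete quotient of $\St(\B)$ by the tensor ideal generated by $I$. The closed $1$-manifolds generate this quotient, so only the mapping spectra need to be compared. They can be computed by localizing $\Fun(\B,\mathrm{Spectra})$ away from the subcategory $\mathcal L$ generated under shifts and colimits by the functors $\Sigma^\infty_+\B(N,-)$ with $N$ not closed. The local objects are the functors which vanish on all such $N$.

For closed $M$, let $J\subset\B(M,-)$ be the subfunctor of surfaces with non-empty free boundary. The cofibre of $\Sigma^\infty_+J\to\Sigma^\infty_+\B(M,-)$ is local, and its value at a closed $N$ is $\Sigma^\infty_+\B^{cl}(M,N)$. So it is enough to show that $\Sigma^\infty_+J$ lies in $\mathcal L$.

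Let $H:\emptyset\to I$ be the half-disc. Gluing in copies of $H$ makes
\[
[k]\mapsto\B(I^{\sqcup(k+1)}\sqcup M,-)
\]
into a semi-simplicial object augmented to $J$. By Theorem \ref{slice}, its fibre over $W$ is $[k]\mapsto\Emb(H^{\sqcup(k+1)},W)$. This is equivalent to the semi-simplicial space of ordered configurations of $k+1$ distinct points in the interior of the free boundary of $W$.

The latter is a topological flag complex: the simplices form open subsets of the powers of the vertex space, defined by a condition on pairs. It is non-empty, and any finite set of vertices has a common neighbour. Such a complex has weakly contractible realization \cite[Theorem 6.2]{grw}. So $J$ is the realization of the semi-simplicial object, and $\Sigma^\infty_+J\in\mathcal L$.
\end{proof}

\subsection{The classification of extensions}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\mathcal X$ be the space of pairs $(Z,p)$ such that $pZ$ is minimal and $(1-p)Z$ vanishes on $I$. By part (1) and Propositions \ref{split} and \ref{closed}, $\mathcal X$ is the product of the space of nondegenerate open theories with the space of closed theories. The first projection is $(Z,p)\mapsto pZ|_\Op$.

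By Lemma \ref{idem}, the map $(Z,p)\mapsto Z$ has discrete fibres. It therefore suffices to prove two things.
\begin{enumerate}
\item[(a)] If $(Z,p)\in\mathcal X$, then $Z|_\Op$ is nondegenerate and $p$ is determined by $Z$.
\item[(b)] If $Z|_\Op$ is nondegenerate, then there is a $p$ with $(Z,p)\in\mathcal X$, and an equivalence $pZ|_\Op\simeq Z|_\Op$ natural in $Z$.
\end{enumerate}

For (a), the counit $\widetilde M\to M$ from the proof of Proposition \ref{incoming} gives a transformation $pZ\to Z$ of functors on $\A$, compatible with tensor products. It is an equivalence on $I$. Since $\phi$ is natural for such transformations and $pZ$ is minimal, the map $\phi:HH(A)\to Z(S^1)$ is identified with the inclusion of the summand $pZ(S^1)$.

Hence the image of $\phi$ in the commutative ring $\pi_0\C(\one,Z(S^1))$ is the ideal generated by $p$, and this determines the idempotent $p$. By Theorem \ref{bsz}, the Mukai pairing is the pull-back of $Z(\beta)$ along $\phi$. So it is $pZ(\beta)$, which is perfect.

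For (b), let $Z_0$ be the minimal extension of $Z|_\Op$. The counit of Theorem \ref{bsz} is a monoidal transformation $\psi:Z_0\to Z$ on $\B^+$. Regard it as a tensor functor from $\B^+$ to the arrow category of $\C$. A monoidal transformation $\one\to\psi\partial$ on $\R$ is the same as one $\one\to Z_0\partial$, and we have the tautological one.

By Lemma \ref{adjoin}, $\psi$ therefore extends to a monoidal transformation on $\B^+[\R]$. Its source is $Z_0q$. Its target is the restriction of $(Z,p)$, where $p$ is the image of the unit of $Z_0(S^1)$. Composing with $s$ gives a monoidal transformation $Z_0\to pZ$ on all of $\B$. As every object of $\B$ has a dual, this is an equivalence. So $pZ$ is minimal and $pZ|_\Op\simeq Z|_\Op$, and every step is natural in $Z$.

Finally, $\psi_I$ is an equivalence which commutes with $e_I$. So $p$ acts as the identity on $Z(I)$, and $(1-p)Z$ vanishes on $I$.
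\end{proof}

Nondegeneracy cannot be dropped from part (2). Let $k$ have characteristic $\ell>0$. Let $A=k[t]/t^\ell$ and $C_m=k[y]/y^m$ with $m\ge2$, each with the top coefficient as its trace. Map $C_m\to A$ by $y\mapsto0$. The adjoint of this map lands in $k\,y^{m-1}$, so the composite $A\to C_m\to A$ is zero. The other side of the Cardy relation is multiplication by $\ell t^{\ell-1}=0$. By the classification of full theories in vector spaces \cite{ms,lp}, each pair $(A,C_m)$ defines a full theory. The rings $C_m$ are local, so this single open theory has infinitely many indecomposable extensions.

For degenerate algebras, Theorem \ref{envelope} still picks out the full theories among the positive boundary ones, but I do not classify them.

\end{document}
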